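\documentclass[11pt]{amsart}

\usepackage{amssymb,amsmath,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage[colorlinks=true,linkcolor=red,citecolor=purple,urlcolor=blue]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{question}[theorem]{Question}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Frac}{\operatorname{Frac}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\Fp}{\mathbb{F}_p}
\newcommand{\Fpbar}{\overline{\mathbb{F}}_p}
\newcommand{\bA}{\mathbb{A}}
\newcommand{\cO}{\mathcal{O}}

\begin{document}

\title[Surface singularities without regular finite covers]
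{Simply connected surface singularities without regular finite covers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every prime $p$ we construct two-dimensional complete normal local domains, of equal characteristic $p$ and of mixed characteristic $(0,p)$, which have trivial local fundamental group and no regular module-finite extension. This gives a negative answer to a question of M.~Artin from 1977. The residue field can be any algebraically closed field of characteristic $p$ other than $\Fpbar$. We also obtain rational singularities with finite cyclic local fundamental group and no regular finite cover, and a morphism $\bA^3\to\bA^1$ which no finite cover makes generically smooth.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A singular point can be improved by a birational modification, which replaces it with a subvariety, or by a finite extension of its local ring, after which it is still a point. This paper is about the limits of the second method. By a \textit{surface singularity} we mean a two-dimensional complete normal local domain $(R,\fm)$ with algebraically closed residue field. A \textit{finite cover} of $R$ is a module-finite normal domain extension $R\subseteq S$. Tavanfar \cite{Tavanfar}, completing work of Kawamata and Griffith, proved that $S$ can always be chosen quasi-Gorenstein, and indeed that this holds in any dimension. The best one can hope for is that $S$ be regular. When is this possible?

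There is one evident obstruction. The \textit{local fundamental group} of $R$ is the \'etale fundamental group $\pi_1(U)$ of the punctured spectrum $U=\Spec(R)\setminus\{\fm\}$. If $S$ is a regular finite cover, then its punctured spectrum is simply connected by purity. So it dominates every connected finite \'etale cover of $U$, and $\pi_1(U)$ is finite. In equal characteristic zero there is no other obstruction: by the theorem of Mumford and Flenner \cite{Mumford,Flenner}, a surface singularity with trivial local fundamental group is regular.

The theorem of Mumford and Flenner fails in characteristic $p$, as the normal singularities $z^p=f(x,y)$ show. However, these have the regular finite cover $k[[x^{1/p},y^{1/p}]]$. The following theorem provides much less obvious regular covers.

\begin{theorem}[Artin \cite{Artin}; Carvajal-Rojas, Ma, Polstra, Schwede and Tucker \cite{CMPST}]\label{TheoremArtin}
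A surface singularity which is a rational double point has a regular finite cover, provided that it has equal characteristic $p>0$, or mixed characteristic $(0,p)$ with $p>5$.
\end{theorem}

Artin proved his case of this theorem as evidence for a positive answer to the following question; see \cite{Artin} and the introduction of \cite{EsnaultViehweg}.

\begin{question}[Artin]\label{QuestionArtin}
Let $R$ be a surface singularity of characteristic $p>0$ whose local fundamental group is finite. Does $R$ have a regular finite cover?
\end{question}

Esnault and Viehweg \cite{EsnaultViehweg} and Liedtke, Martin and Matsumoto \cite{LMM} obtained versions of Mumford's theorem in characteristic $p$ under stronger hypotheses, which involve torsors under non-reduced group schemes. To our knowledge Question \ref{QuestionArtin} itself has remained open. It is a local counterpart of Shioda's conjecture that simply connected supersingular surfaces are unirational, which was disproved by Church \cite{Church}.

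We show that the answer is negative for every prime $p$. Let $k$ be an algebraically closed field of characteristic $p$, let $\lambda\in k$ be transcendental over $\Fp$, and let $q\ge 4$ be a power of $p$. Then
\[
 R=k[[x,y,z]]\big/\big(z^q+x^{2q+1}+y^{2q+1}+x^{q+1}y^q(z+\lambda)\big)
\]
is a surface singularity with \emph{trivial} local fundamental group and no regular finite cover. In fact no finite cover of $R$ is $F$-injective, and none is graded (Theorem \ref{TheoremEqual}). The same equation gives a mixed characteristic surface singularity with trivial local fundamental group and no regular finite cover (Theorem \ref{TheoremMixed}). In both settings, a quotient by a cyclic group is a \emph{rational} singularity with finite local fundamental group and no regular finite cover (Theorem \ref{TheoremRational}). Thus Theorem \ref{TheoremArtin} does not extend to rational singularities with finite local fundamental group. In the last section we deduce that generic smoothness cannot be restored in characteristic $p$ by passing to finite covers. The transcendence of $\lambda$ is needed in our computation of the fundamental group, so we do not settle Question \ref{QuestionArtin} for the single residue field $\Fpbar$.

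Our approach has two independent halves. The ring $R$ comes from a regular ring over an imperfect field by a purely inseparable extension of that field, and so its local fundamental group is trivial. This source of simply connected singularities is due to Schr\"oer \cite{Schroer}. The new half is an obstruction to regular covers, by infinite descent. Our equation is built so that any solution in a regular ring $S$ is very close to a triple of $q$-th powers. Hensel's lemma turns this triple into an exact solution, and we take $q$-th roots and repeat. The model for this argument is the familiar fact that a map with zero differential factors through Frobenius, which is also used in \cite{Church}; here the differential is only small. The passage to mixed characteristic is in the spirit of the close local fields of Krasner and Deligne \cite{Deligne}, and uses the rigidity of Frobenius modules of finite height, an idea that we take from the theory of Fontaine \cite{Fontaine}.

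\section{No regular finite cover: the equal characteristic case}

Throughout the paper, $k$ is an algebraically closed field of characteristic $p>0$, and $q\ge 4$ is a power of $p$. For $\lambda\in k$ we set
\begin{equation}\label{EquationF}
 d=2q+1,\qquad \delta=x^{q+1}y^q,\qquad F_\lambda=z^q+x^d+y^d+\delta\,(z+\lambda).
\end{equation}
Let $V_\lambda\subset\bA^3_k$ be the surface $F_\lambda=0$, and put
\[
 P=k[[x,y]],\qquad R_\lambda=k[[x,y,z]]/(F_\lambda)=P[z]/(F_\lambda).
\]

\begin{lemma}\label{LemmaNormal}
The origin is the only singular point of $V_\lambda$. The surface $V_\lambda$ is normal and irreducible, and $R_\lambda$ is a surface singularity.
\end{lemma}

\begin{proof}
The partial derivatives of $F_\lambda$ with respect to $x,y,z$ are
\[
 x^{2q}+x^qy^q(z+\lambda),\qquad y^{2q},\qquad \delta .
\]
They vanish together exactly where $x=y=0$, and there $F_\lambda=z^q$. So $V_\lambda$ and $R_\lambda$ are normal by Serre's criterion. Every component of $V_\lambda$ is finite and surjective over the $(x,y)$-plane, hence contains the origin. Therefore there is only one component.
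\end{proof}

We will use three standard facts about finite \'etale covers.
\begin{enumerate}[(a)]
\item\label{itm:Purity} The punctured spectrum of a strictly henselian regular local ring of dimension at least two is simply connected \cite[X, Th\'eor\`eme 3.4]{SGA2}.
\item\label{itm:Topological} An integral, radicial and surjective morphism induces an equivalence on finite \'etale covers \cite[VIII, Th\'eor\`eme 1.1]{SGA4}.
\item\label{itm:Elkik} The punctured spectra of a Noetherian henselian local ring and of its completion have the same finite \'etale covers \cite[Th\'eor\`eme 5]{Elkik}.
\end{enumerate}
The next proposition is an instance of Schr\"oer's observation in \cite{Schroer}. We include the proof.

\begin{proposition}\label{PropositionSimplyConnected}
If $\lambda$ is transcendental over $\Fp$, then the local fundamental group of $R_\lambda$ is trivial.
\end{proposition}

\begin{proof}
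Put $c=\lambda^q$. Extend $c$ to a transcendence basis of $k$ over $\Fp$, and let $K$ be the separable closure in $k$ of the field generated by this basis. Then $k/K$ is purely inseparable and $c\notin K^p$. Consider
\begin{equation}\label{EquationTwistedForm}
 A_0=K[x,y,w]\big/\big(w^q-c+x^d+y^d+\delta w\big).
\end{equation}
The substitution $w=z+\lambda$ identifies $A_0\otimes_Kk$ with the coordinate ring of $V_\lambda$.

The quotient $A_0/(x,y)=K[w]/(w^q-c)$ is a separably closed field. So $(x,y)$ is a maximal ideal of $A_0$, of height two and with two generators. The henselization $A$ of $A_0$ at this ideal is therefore a strictly henselian \emph{regular} local ring of dimension two, and its punctured spectrum is simply connected by \ref{itm:Purity}.

The morphism $\Spec(A\otimes_Kk)\to\Spec(A)$ is integral, radicial and surjective. Thus $A\otimes_Kk$ is local, and its punctured spectrum is simply connected by \ref{itm:Topological}. Since henselization commutes with integral base change, $A\otimes_Kk$ is the henselization of $V_\lambda$ at the origin. Its completion is $R_\lambda$, and we conclude by \ref{itm:Elkik}.
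\end{proof}

We turn to the obstruction to regular covers, for which $\lambda\in k$ may be arbitrary. Let $(S,\fm_S)$ be a two-dimensional complete local $k$-algebra with residue field $k$. A \textit{parametric solution} of $F_\lambda$ in $S$ is a triple $(x,y,z)$ of elements of $\fm_S$ such that $F_\lambda(x,y,z)=0$ and $x,y$ is a system of parameters. Every finite cover of $R_\lambda$ contains a parametric solution. We write $S^q$ for the subring of $q$-th powers. The following lemma is the key step of the paper.

\begin{lemma}\label{LemmaDescent}
Let $T\subseteq S$ be a module-finite inclusion of two-dimensional complete local $k$-algebras with residue field $k$. Assume that $S^q\subseteq T$, and that the $T$-module $M=S/T$ is zero or maximal Cohen--Macaulay. If $(x,y,z)$ is a parametric solution of $F_\lambda$ in $S$, then there is a parametric solution $(x',y',z')$ of $F_\lambda$ in $T$ with $(x',y')S=(x,y)S$.
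\end{lemma}

\begin{proof}
We may assume that $M\ne0$. Put $w=z+\lambda$, $X=x^q$, $Y=y^q$ and $\fq=(X,Y)S$. The equation reads
\begin{equation}\label{EquationFrobeniusLinear}
 z^q+X^2\cdot x+XY\cdot xw+Y^2\cdot y=0,
\end{equation}
and $z^q$, $X$, $Y$ lie in $T$. We denote classes in $M$ by a bar. Every system of parameters of $T$ is a regular sequence on $M$.

\smallskip
\textbf{Step 1: approximating $x,y,z$ by elements of $T$.} From \eqref{EquationFrobeniusLinear} we get
\[
 X^2\,\overline{x}+XY\,\overline{xw}+Y^2\,\overline{y}=0\quad\text{in } M.
\]
Since $X,Y$ is regular on $M$ in either order, there are $a,b\in S$ with $\overline x=Y\overline a$ and $\overline y=X\overline b$. Substituting and cancelling $XY$ gives
\begin{equation}\label{EquationXW}
 \overline{xw}=-X\overline a-Y\overline b .
\end{equation}
The elements $x_0=x-Ya$ and $y_0=y-Xb$ lie in $\fm_T$. By Nakayama's lemma $(x_0,y_0)S=(x,y)S$. In particular $x_0,y_0$ is a system of parameters of $T$, and if we put $X_0=x_0^q$ and $Y_0=y_0^q$, then $\fq=(X_0,Y_0)S$.

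We have $xw-x_0w\in\fq$. Together with \eqref{EquationXW} this gives $x_0\overline w\in(x_0^q,Y_0)M$. As $x_0$ is a nonzerodivisor on $M/Y_0M$, it follows that $\overline w\in(x_0^{q-1},Y_0)M$. So we can write
\[
 w=w_0+\varepsilon\quad\text{with } w_0\in T\text{ and }\varepsilon\in(x_0^{q-1},Y_0)S .
\]
Set $z_0=w_0-\lambda=z-\varepsilon$, which lies in $\fm_T$.

\smallskip
\textbf{Step 2: the size of the error.} The differences
\[
 x-x_0,\qquad y-y_0,\qquad xw-x_0w_0=(x-x_0)w+x_0\varepsilon
\]
lie in $\fq$. The differences
\[
 X-X_0=Y^qa^q,\qquad Y-Y_0=X^qb^q,\qquad z^q-z_0^q=\varepsilon^q
\]
lie in $\fq^{q-1}$, which is contained in $\fq^3$ because $q\ge4$. Comparing $F_\lambda(x_0,y_0,z_0)$ with \eqref{EquationFrobeniusLinear} term by term, we obtain
\[
 F_\lambda(x_0,y_0,z_0)\in \fq^3\cap T .
\]
The module $M$ is free over $k[[x_0,y_0]]$, so the inclusion $T\subseteq S$ splits over this ring. Hence $\fq^3\cap T=(X_0,Y_0)^3T$, and there are $e_1,\dots,e_4\in T$ with
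\[
 F_\lambda(x_0,y_0,z_0)=e_1X_0^3+e_2X_0^2Y_0+e_3X_0Y_0^2+e_4Y_0^3 .
\]

\smallskip
\textbf{Step 3: removing the error inside $T$.} Let $t=(t_1,\dots,t_4)$ be indeterminates, and put
\[
 \alpha=X_0t_1+Y_0t_2,\qquad \beta=X_0t_3+Y_0t_4 .
\]
Since $q\ge 4$, both $\alpha^q$ and $\beta^q$ lie in $(X_0,Y_0)^4T[t]$. Modulo this ideal we therefore have
\[
 F_\lambda(x_0+\alpha,y_0+\beta,z_0)\equiv F_\lambda(x_0,y_0,z_0)+(X_0^2+X_0Y_0w_0)\alpha+Y_0^2\beta .
\]
It follows that
\[
 F_\lambda(x_0+\alpha,y_0+\beta,z_0)=G_1X_0^3+G_2X_0^2Y_0+G_3X_0Y_0^2+G_4Y_0^3
\]
for polynomials $G_i\in T[t]$ which satisfy, modulo $\fm_TT[t]$,
\begin{align*}
 G_1&\equiv e_1+t_1, & G_2&\equiv e_2+w_0t_1+t_2,\\
 G_3&\equiv e_3+w_0t_2+t_3, & G_4&\equiv e_4+t_4 .
\end{align*}
Over the residue field, $G_1=\dots=G_4=0$ is a system of linear equations with invertible matrix. By Hensel's lemma it has a solution $t\in T^4$. For this solution put $x'=x_0+\alpha$, $y'=y_0+\beta$ and $z'=z_0$. Then $F_\lambda(x',y',z')=0$. Finally, $(x',y')T=(x_0,y_0)T$ by Nakayama's lemma.
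\end{proof}

A surface singularity $S$ of characteristic $p$ is \textit{$F$-injective} if Frobenius acts injectively on $H^2_{\fm_S}(S)$. This holds when $S$ is regular, and more generally when it is $F$-pure or $F$-rational. We call $S$ \textit{graded} if it is the completion $\prod_{i\ge0}S_i$ of a finitely generated $\mathbb N_0$-graded algebra over a field $S_0$. In that case $S_0$ is the coefficient field of $S$, which is unique because the residue field is perfect.

\begin{proposition}\label{PropositionNoSolution}
Let $S$ be a surface singularity with coefficient field $k$, which is $F$-injective or graded. Then for every $\lambda\in k$, the polynomial $F_\lambda$ has no parametric solution in $S$.
\end{proposition}

\begin{proof}
We construct a chain $S=T_0\supseteq T_1\supseteq\cdots$ such that each inclusion $T_{e+1}\subseteq T_e$ satisfies the hypotheses of Lemma \ref{LemmaDescent}, and such that
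\begin{equation}\label{EquationIntersection}
 \bigcap_{e\ge0}\fm_{T_e}S=0 .
\end{equation}

Suppose that $S$ is $F$-injective, and take $T_e=S^{q^e}$. Since $k$ is perfect, $T_e$ contains $k$ and $S$ is finite over $T_e$. Each inclusion $T_{e+1}\subseteq T_e$ is isomorphic, as a ring homomorphism, to $S^q\subseteq S$. The rings $S^q$ and $S$ have depth two. Thus the long exact sequence of local cohomology gives $H^0_{\fm}(S/S^q)=0$ and
\[
 H^1_{\fm}(S/S^q)=\ker\big(H^2_{\fm}(S^q)\to H^2_{\fm}(S)\big),
\]
where $\fm$ is the maximal ideal of $S^q$. This is the kernel of an iterate of Frobenius, so it vanishes, and $S/S^q$ is maximal Cohen--Macaulay. We have \eqref{EquationIntersection} because $\fm_{T_e}\subseteq\fm_S^{q^e}$.

Suppose that $S$ is graded, and take the completed Veronese subrings $T_e=\prod_{i\ge0}S_{q^ei}$. Then $T_e^q\subseteq T_{e+1}$. The quotient $T_e/T_{e+1}$ is a direct summand of $S$ as a $T_{e+1}$-module, so it is zero or maximal Cohen--Macaulay. We have \eqref{EquationIntersection} because $\fm_{T_e}S\subseteq\prod_{i\ge q^e}S_i$.

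Now let $(x,y,z)$ be a parametric solution in $S$. Repeated use of Lemma \ref{LemmaDescent} gives, for every $e$, a parametric solution $(x_e,y_e,z_e)$ in $T_e$ with $(x_e,y_e)S=(x,y)S$. By \eqref{EquationIntersection} we get $x=y=0$, a contradiction.
\end{proof}

We can now answer Question \ref{QuestionArtin}.

\begin{theorem}\label{TheoremEqual}
Let $k\ne\Fpbar$ be an algebraically closed field of characteristic $p>0$, let $\lambda\in k$ be transcendental over $\Fp$, and let $q\ge4$ be a power of $p$. Then
\[
 R_\lambda=k[[x,y,z]]\big/\big(z^q+x^{2q+1}+y^{2q+1}+x^{q+1}y^q(z+\lambda)\big)
\]
is a surface singularity with trivial local fundamental group. No finite cover of $R_\lambda$ is $F$-injective or graded. In particular, $R_\lambda$ has no regular finite cover.
\end{theorem}

\begin{proof}
A finite cover of $R_\lambda$ is a surface singularity with coefficient field $k$ which contains a parametric solution of $F_\lambda$. So the theorem follows from Lemma \ref{LemmaNormal} and Propositions \ref{PropositionSimplyConnected} and \ref{PropositionNoSolution}.
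\end{proof}

\begin{remark}
In the proof of Proposition \ref{PropositionSimplyConnected}, the henselian local ring $A\otimes_Kk$ of $V_\lambda$ has the same perfection as the regular ring $A$. The first ring has no regular finite cover, since its completion has none. Consequently, no invariant of the perfection of a local ring, and in particular no invariant of its \'etale site, can decide whether it has a regular finite cover.
\end{remark}

\begin{remark}
For $\lambda\in\Fpbar$, Proposition \ref{PropositionNoSolution} still shows that $R_\lambda$ has no regular finite cover. We do not know whether the local fundamental group of $R_\lambda$ is finite for any such $\lambda$.
\end{remark}

\section{No regular finite cover: the mixed characteristic case}

In this section we fix $\lambda\in k$ transcendental over $\Fp$, and write $F=F_\lambda$ and $R=R_\lambda$. Let $W$ be the ring of Witt vectors of $k$, let $[\lambda]\in W$ be the Teichm\"uller lift of $\lambda$, and let $N\ge 6p$ be an integer. With $d$ and $\delta$ as in \eqref{EquationF}, put
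\begin{equation}\label{EquationMixed}
\begin{gathered}
 P'=W[[x,y]]/(p-\delta^N),\qquad R'=P'[z]/(F'),\\
 F'=z^q+x^d+y^d+\delta\,(z+[\lambda]).
\end{gathered}
\end{equation}
Then $P'$ is a two-dimensional regular local ring of mixed characteristic with maximal ideal $(x,y)$. We have identifications
\begin{equation}\label{EquationClose}
 P'/\delta^N=P/\delta^N\qquad\text{and}\qquad R'/\delta^N=R/\delta^N .
\end{equation}
We will carry both properties of $R$ across these identifications. The main point is Proposition \ref{PropositionMixedSimplyConnected}, where one value of $N$ has to work for \'etale covers of all degrees. We begin with three lemmas.

\begin{lemma}\label{LemmaMixedNormal}
The ring $R'$ is a surface singularity, and $\partial F'/\partial z$ equals $\delta$ times a unit of $R'$.
\end{lemma}

\begin{proof}
The ring $R'$ is finite and free over $P'$, and $F'\equiv z^q$ modulo $(x,y)$. So it is a complete Cohen--Macaulay local ring of dimension two. As $q\in\delta^NR'$, the derivative $qz^{q-1}+\delta$ is $\delta$ times a unit. Hence $R'[1/\delta]$ is \'etale over $P'$, and therefore regular. At a height one prime containing $\delta$, the embedding dimension of $R'$ depends only on $R'/\delta^2=R/\delta^2$, so it is one by Lemma \ref{LemmaNormal}. Thus $R'$ is normal.
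\end{proof}

\begin{lemma}\label{LemmaRoot}
Let $C$ be a $\delta$-adically complete $P$-algebra, and let $z_0\in C$ satisfy $F(x,y,z_0)\in\delta^2C$. Then there is $z_1\in z_0+\delta C$ with $F(x,y,z_1)=0$.
\end{lemma}

\begin{proof}
Write $F(x,y,z_0)=\delta^2e$. For $t\in C$ we have
\[
 F(x,y,z_0+\delta t)=\delta^2\big(e+t+\delta^{q-2}t^q\big).
\]
The map $t\mapsto -e-\delta^{q-2}t^q$ is a $\delta$-adic contraction of $C$, so it has a fixed point.
\end{proof}

A \textit{$\varphi$-module} is a finite free $P$-module $M$ with an additive map $\varphi\colon M\to M$ such that $\varphi(cm)=c^p\varphi(m)$ for $c\in P$. It has \textit{height at most $h$} if the submodule generated by $\varphi(M)$ contains $\delta^hM$. Equivalently, the matrix $\Phi$ of $\varphi$ is invertible over $P[1/\delta]$ and $\delta^h\Phi^{-1}$ has entries in $P$. The tensor product of $\varphi$-modules of heights at most $h$ and $h'$ has height at most $h+h'$. A \textit{morphism} of $\varphi$-modules is a $P$-linear map which commutes with $\varphi$.

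\begin{lemma}\label{LemmaRigidity}
Let $M_1,M_2$ be $\varphi$-modules, with $M_1$ of height at most $h$. Let $s$ be an integer with $(p-1)s>h$.
\begin{enumerate}[(i)]
\item\label{itm:Existence} A $P$-linear map $M_1\to M_2$ which commutes with $\varphi$ modulo $\delta^{s+h}$ is congruent modulo $\delta^s$ to a morphism.
\item\label{itm:Uniqueness} Two morphisms $M_1\to M_2$ which are congruent modulo $\delta^s$ are equal.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose bases, and let $\Phi_1,\Phi_2$ be the matrices of $\varphi$. For a matrix $G$ over $P$, let $G^{(p)}$ be the matrix of $p$-th powers of its entries. Then $G$ defines a morphism if and only if it is fixed by
\[
 \Theta(G)=\Phi_2\,G^{(p)}\,\Phi_1^{-1}.
\]
If $G\equiv G'$ modulo $\delta^n$ with $n\ge s$, then $\Theta(G)-\Theta(G')$ has entries in $\delta^{pn-h}P$, and $pn-h>n$. This proves \ref{itm:Uniqueness}. Under the hypothesis of \ref{itm:Existence}, the matrix $\Theta(G)-G$ has entries in $\delta^sP$. So the iterates $\Theta^i(G)$ converge $\delta$-adically to a fixed point which is congruent to $G$ modulo $\delta^s$.
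\end{proof}

\begin{proposition}\label{PropositionMixedSimplyConnected}
The local fundamental group of $R'$ is trivial.
\end{proposition}

\begin{proof}
Take a connected finite \'etale cover of degree $r$ of the punctured spectrum of $R'$, and let $B'$ be the normalization of $R'$ in it. We must show that $r=1$. The ring $B'$ is a normal local domain of dimension two, so it is free over $P'$. Let $b_1,\dots,b_m$ be a basis, where $m=rq$.

\smallskip
\textbf{Step 1: a bound for the height which is independent of $r$.} Let $\Tr$ be the trace from $\Frac(B')$ to $\Frac(P')$, and let $b_1^*,\dots,b_m^*\in\Frac(B')$ be the dual basis. By Euler's formula and Lemma \ref{LemmaMixedNormal}, the trace dual of $R'$ over $P'$ is $\delta^{-1}R'$. Since $B'$ is \'etale over $R'$ in codimension one, the trace dual of $B'$ over $P'$ agrees with $\delta^{-1}B'$ at every height one prime of $P'$. Both modules are free, so they are equal. Thus
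\begin{equation}\label{EquationDual}
 a_i:=\delta b_i^*\in B'\qquad(1\le i\le m).
\end{equation}
The element $\sum_i b_i^*\otimes b_i$ is the diagonal idempotent of $\Frac(B')\otimes_{\Frac(P')}\Frac(B')$. Hence in $B'\otimes_{P'}B'$ we have
\[
 \delta^{p-1}\sum_i a_i\otimes b_i=\Big(\sum_i a_i\otimes b_i\Big)^p\equiv\sum_i a_i^p\otimes b_i^p\pmod p .
\]
For $b\in B'$, apply the map $u\otimes v\mapsto\Tr(bu)v$ to this congruence. Recalling that $p=\delta^N$, we obtain
\begin{equation}\label{EquationHeight}
 \delta^pb\equiv\sum_i\Tr(ba_i^p)\,b_i^p\pmod{\delta^NB'} .
\end{equation}

By \eqref{EquationClose}, the ring $\overline B=B'/\delta^NB'$ has characteristic $p$ and is free over $P/\delta^N$. Put $M=P^m$, and identify $M/\delta^NM$ with $\overline B$ by means of the $b_i$. Lifting the elements $b_i^p$ to $M$, we make $M$ a $\varphi$-module in such a way that $\varphi$ induces the Frobenius endomorphism of $\overline B$. By \eqref{EquationHeight}, the submodule generated by $\varphi(M)$ and $\delta^NM$ contains $\delta^pM$. As $N>p$, Nakayama's lemma shows that $M$ has height at most $p$.

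\smallskip
\textbf{Step 2: a ring structure on $M$.} Lift the multiplication and the unit of $\overline B$ to linear maps $M\otimes_PM\to M$ and $P\to M$. These commute with $\varphi$ modulo $\delta^N$, because Frobenius is a ring endomorphism of $\overline B$. We apply Lemma \ref{LemmaRigidity} with $s=4p$. Note that $(p-1)s>3p$ and $s+2p\le N$.

By part \ref{itm:Existence}, the two maps are congruent modulo $\delta^{4p}$ to morphisms of $\varphi$-modules, which we take as a multiplication and a unit for $M$. The unit, commutative and associative laws assert that certain morphisms with source $M$, $M^{\otimes2}$ and $M^{\otimes3}$ are equal. These sources have height at most $3p$, and the laws hold modulo $\delta^{4p}$. So they hold by part \ref{itm:Uniqueness}. We have constructed a commutative finite free $P$-algebra $B$ of rank $m$ with an isomorphism of algebras
\begin{equation}\label{EquationCloseCovers}
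 B/\delta^{4p}B\cong B'/\delta^{4p}B' .
\end{equation}

Choose $z_0\in B$ corresponding to $z\in B'$ under \eqref{EquationCloseCovers}. Lemma \ref{LemmaRoot} gives a root of $F$ in $B$ which is congruent to $z_0$ modulo $\delta$. This makes $B$ an $R$-algebra, and $B/\delta B\cong B'/\delta B'$ as algebras over $R/\delta=R'/\delta$. In particular $B$ is local.

\smallskip
\textbf{Step 3: $B$ is \'etale over the punctured spectrum $U$ of $R$.} Let $\Gamma$ and $\Gamma'$ be the matrices of the trace forms of $B$ over $P$ and of $B'$ over $P'$. They are congruent modulo $\delta^{4p}$ by \eqref{EquationCloseCovers}, and $\delta\,(\Gamma')^{-1}$ has entries in $P'$ by \eqref{EquationDual}. So there is a matrix $H$ over $P$ with $\Gamma H\equiv\delta\cdot\mathrm{id}$ modulo $\delta^{4p}$, and $\Gamma$ is invertible over $P[1/\delta]$. Hence $B[1/\delta]$ is \'etale over $P[1/\delta]$. So is $R[1/\delta]$, and therefore $B[1/\delta]$ is \'etale over $R[1/\delta]$.

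Next let $\fp\in U$ contain $\delta$. The algebra $B/\delta B\cong B'/\delta B'$ is \'etale over $R/\delta=R'/\delta$ at $\fp$. Since $\delta$ is a nonzerodivisor on $B$ and on $R$, the module $B_\fp$ is free over $R_\fp$. Its fibre at $\fp$ is \'etale, so $B_\fp$ is \'etale over $R_\fp$.

\smallskip
By Proposition \ref{PropositionSimplyConnected}, the degree $r$ cover of $U$ defined by $B$ is trivial. Both $B$ and $R$ have depth two, so taking sections over $U$ gives $B\cong R^r$ as rings. As $B$ is local, $r=1$.
\end{proof}

\begin{theorem}\label{TheoremMixed}
Let $k\ne\Fpbar$ be an algebraically closed field of characteristic $p>0$. The ring $R'$ of \eqref{EquationMixed} is a surface singularity of mixed characteristic $(0,p)$ with residue field $k$. Its local fundamental group is trivial, and it has no regular finite cover.
\end{theorem}

\begin{proof}
In view of Lemma \ref{LemmaMixedNormal} and Proposition \ref{PropositionMixedSimplyConnected}, only the last assertion remains. Suppose that $S$ is a regular finite cover of $R'$. A regular system of parameters of $S$ defines a surjection $W[[s,t]]\to S$. Lift $x,y,z\in\fm_S$ to elements $\tilde x,\tilde y,\tilde z$ of the ideal $(s,t)$ of $W[[s,t]]$, and put $\tilde\delta=\tilde x^{q+1}\tilde y^q$. The element $p-\tilde\delta^N$ lies in the kernel of the surjection, and it is part of a regular system of parameters of $W[[s,t]]$. As $\dim S=2$, it generates the kernel. Therefore
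\[
 S/pS=k[[s,t]]/(\tilde\delta^N),
\]
where we use the same letters for images in $k[[s,t]]$.

It follows that $k[[s,t]]/(\tilde x,\tilde y)=S/(x,y)$ has finite length, and that $F(\tilde x,\tilde y,\tilde z)$ lies in $\tilde\delta^Nk[[s,t]]$. We apply Lemma \ref{LemmaRoot} to $k[[s,t]]$, regarded as a $P$-algebra through $\tilde x,\tilde y$. It gives a parametric solution of $F$ in $k[[s,t]]$, contrary to Proposition \ref{PropositionNoSolution}.
\end{proof}

\section{No regular finite cover: the rational case}

Recall that a surface singularity is \textit{rational} if $H^1(\widetilde Z,\cO_{\widetilde Z})=0$ for a resolution $\widetilde Z$ of its spectrum. In this section we treat both characteristics together. We let $(Q,E)$ denote either the pair $(P,R_\lambda)$ of Theorem \ref{TheoremEqual} or the pair $(P',R')$ of Theorem \ref{TheoremMixed}. In the second case we write $\lambda$ for $[\lambda]$.

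The integer $d=2q+1$ is prime to $p$. So the group $\mu_d$ of $d$-th roots of unity in $k$, or in $W$, is cyclic of order $d$. The monomials $x^d$, $y^d$ and $\delta$ all have degree $d$. Hence $\mu_d$ acts on $Q$ and $E$ by
\[
 \zeta\cdot(x,y,z)=(\zeta x,\zeta y,z).
\]
Put $\overline Q=Q^{\mu_d}$ and $\overline E=E^{\mu_d}$. Then $\overline E$ is a surface singularity, and it is obtained from $\overline Q$ by adjoining a root $z$ of the monic polynomial $z^q+x^d+y^d+\delta(z+\lambda)$.

\begin{lemma}\label{LemmaRational}
The singularity $\overline E$ is rational.
\end{lemma}

\begin{proof}
Let $Z_0$ be the blow-up of $\Spec(Q)$ in $(x,y)$, and put
\[
 Z=Z_0\times_Q\Spec(E),\qquad \overline Z=Z/\mu_d=(Z_0/\mu_d)\times_{\overline Q}\Spec(\overline E).
\]
The morphism $\overline Z\to\Spec(\overline E)$ is proper, and it is an isomorphism over the punctured spectrum. Since $Q$ is regular we have $H^1(Z_0,\cO_{Z_0})=0$. As $E$ is free over $Q$ and $d$ is invertible, it follows that
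\[
 H^1(\overline Z,\cO_{\overline Z})=\big(H^1(Z_0,\cO_{Z_0})\otimes_QE\big)^{\mu_d}=0 .
\]
By the Leray spectral sequence, it now suffices to show that $\overline Z$ is regular apart from finitely many rational double points.

Consider the chart of $Z_0$ with coordinate $u=x/y$. The exceptional curve is $y=0$, with coordinate ring $k[u]$, and $\mu_d$ fixes $u$. Thus on $Z_0/\mu_d$ the function $\tau=y^d$ cuts out $\Spec(k[u])$, and this chart of $Z_0/\mu_d$ is regular. In its product with the $z$-line, $\overline Z$ is defined by
\[
 z^q+\tau v=0,\qquad\text{where } v=1+u^d+u^{q+1}(z+\lambda).
\]
Modulo $(\tau,z)$, the function $v$ becomes $h=1+\lambda u^{q+1}+u^{2q+1}\in k[u]$. This polynomial is separable, because $h-uh'=1$.

Take a closed point of the curve $\tau=z=0$. If $h$ does not vanish there, then $v$ is a unit and $\overline Z$ is regular at that point. If $h$ vanishes there, then $\tau,z,v$ is a regular system of parameters of the ambient scheme. In that case $\overline Z$ has a rational double point of type $A_{q-1}$ \cite[\S24]{Lipman}.

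One closed point of $\overline Z$ lies outside this chart. Near it we use $u'=y/x$ and $\tau'=x^d$, and the equation is $z^q+\tau'\big(1+u'^d+u'^q(z+\lambda)\big)=0$. The point is $u'=\tau'=z=0$, and $\overline Z$ is regular there.
\end{proof}

\begin{theorem}\label{TheoremRational}
Let $k\ne\Fpbar$ be an algebraically closed field of characteristic $p>0$, and let $q\ge4$ be a power of $p$. Both in equal and in mixed characteristic, there is a rational surface singularity with residue field $k$ whose local fundamental group is cyclic of order $2q+1$ and which has no regular finite cover.
\end{theorem}

\begin{proof}
We take $\overline E$, which is rational by Lemma \ref{LemmaRational}. Let $U$ and $\overline U$ be the punctured spectra of $E$ and $\overline E$. At each point of $U$ one of $x,y$ is a unit, so $\mu_d$ acts freely on $U$, and $U\to\overline U$ is an \'etale Galois cover with group $\mu_d$. Since $U$ is simply connected, $\pi_1(\overline U)\cong\mu_d$.

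Suppose that $S$ is a regular finite cover of $\overline E$. Its punctured spectrum is simply connected, so the map from it to $\overline U$ lifts to $U$. Taking global sections gives a homomorphism of $\overline E$-algebras $E\to S$. It is finite, and it is injective because $E$ and $S$ are domains of the same dimension. This contradicts Theorem \ref{TheoremEqual} or Theorem \ref{TheoremMixed}.
\end{proof}

\section{Applications to projective surfaces and to generic smoothness}

Our examples in equal characteristic are algebraic, so they have global consequences.

\begin{corollary}
Let $k\ne\Fpbar$ be an algebraically closed field of characteristic $p>0$. There are normal projective surfaces $X_1$ and $X_2$ over $k$, each with exactly one singular point, such that:
\begin{enumerate}[(i)]
\item the singular point of $X_1$ has trivial local fundamental group;
\item $X_2$ is a rational surface, and its singular point is a rational singularity with finite cyclic local fundamental group;
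\item neither $X_1$ nor $X_2$ is the image of a smooth surface under a finite morphism.
\end{enumerate}
\end{corollary}

\begin{proof}
Let $\lambda\in k$ be transcendental over $\Fp$. The group $\mu_d$ acts freely on $V_\lambda$ away from the origin, so each of $V_\lambda$ and $V_\lambda/\mu_d$ has exactly one singular point. Take projective closures of these two surfaces and resolve their singularities at infinity. This gives $X_1$ and $X_2$. The equation $z^q+\tau v=0$ in the proof of Lemma \ref{LemmaRational} shows that the function field of $X_2$ is $k(u,z)$. A finite surjection from a smooth surface would give, after completion, a regular finite cover of the singular point. So the assertions follow from Theorems \ref{TheoremEqual} and \ref{TheoremRational}.
\end{proof}

In characteristic $p$, a dominant morphism between smooth varieties need not have a smooth generic fibre. For a family of curves one can repair this by a finite base change followed by normalization. The next corollary shows that for families of surfaces no finite cover of the total space is enough, even when the geometric generic fibre is normal. Here the ground field may be $\Fpbar$.

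\begin{corollary}\label{CorollaryGenericSmoothness}
Let $k_0$ be any algebraically closed field of characteristic $p>0$, let $q\ge4$ be a power of $p$, and consider
\[
 f\colon\bA^3_{k_0}\longrightarrow\bA^1_{k_0},\qquad f(x,y,w)=w^q+x^{2q+1}+y^{2q+1}+x^{q+1}y^qw .
\]
The geometric generic fibre of $f$ is a normal surface. If $g\colon Y\to\bA^3_{k_0}$ is a finite surjective morphism of varieties, and $f\circ g$ factors as $Y\to C\to\bA^1_{k_0}$ through an integral curve $C$, then the generic fibre of $Y\to C$ is not smooth.
\end{corollary}

\begin{proof}
Let $c$ be the coordinate of $\bA^1_{k_0}$, let $k$ be an algebraic closure of $k_0(c)$, and put $\lambda=c^{1/q}$. As in \eqref{EquationTwistedForm}, the geometric generic fibre of $f$ is $V_\lambda$, which is normal by Lemma \ref{LemmaNormal}.

Embed $k_0(C)$ in $k$ over $k_0(c)$. The geometric generic fibre $Y\times_C\Spec(k)$ is a surface. It is a closed subscheme of $Y\times_{\bA^1}\Spec(k)$, hence finite over $V_\lambda$. As $V_\lambda$ is irreducible, it surjects onto $V_\lambda$. If it were smooth, its completed local ring at a point over the origin would be a regular ring containing a parametric solution of $F_\lambda$. This is impossible by Proposition \ref{PropositionNoSolution}.
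\end{proof}

\end{document}
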